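\documentclass[11pt, leqno, a4paper]{amsart}
\usepackage{amssymb,amsthm,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Mat}{Mat}
\newcommand{\bF}{{\mathbb F}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\bV}{{\mathbb V}}
\newcommand{\bfP}{{\mathbf P}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\fa}{{\mathfrak a}}
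\newcommand{\fb}{{\mathfrak b}}
\newcommand{\fq}{{\mathfrak q}}

\begin{document}

\title[Poles of height pairings and vanishing of $\mu$-invariants]{Poles of height pairings and vanishing of Iwasawa $\mu$-invariants over arbitrary number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be any number field. We show that for almost all imaginary quadratic fields $L$, and all but finitely many $\bZ_2$-extensions $L_\infty/L$, the $\mu$-invariant of $KL_\infty/KL$ is zero. For every prime $p$ we prove a similar statement for infinitely many fields $L$ of degree $2p$. We also show that every number field with a complex place has infinitely many cyclic extensions of degree $p$ whose generic $\mu$-invariant vanishes. The proofs use a height pairing in characteristic $p$ whose local terms at auxiliary primes have poles.
\end{abstract}
\maketitle
\tableofcontents

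\section{Introduction}

Let $p$ be a prime number and let $L_p(\chi,s)$ be the $p$-adic $L$-series of a totally odd Hecke character of finite order of a totally real field \cite{cassou, dr}. Apart from a possible pole it is an element of an Iwasawa algebra. Two basic questions concern its order of vanishing at $s=0$ and its order of vanishing at $p$.

The first was predicted by Gross. Spie{\ss} \cite{spiess} obtained the expected lower bound from Shintani cocycles (see also \cite{cd}), and the leading term was computed in \cite{dkv}. What remains is the non-vanishing of a regulator. It follows from the algebraic independence of $p$-adic logarithms, of which a proof has recently been announced (see the account in \cite{shimizu}).

The order of vanishing at $p$ is the $\mu$-invariant. It is tied by the main conjecture \cite{wiles} to Iwasawa's conjecture that $\mu=0$ for the cyclotomic $\bZ_p$-extension of every number field. Ferrero and Washington \cite{fw} proved this for abelian fields. For other $\bZ_p$-extensions $\mu$ can be positive \cite{iwasawa}, but one expects it to vanish generically. More precisely, the invariant $m_0$ attached by Cuoco and Monsky \cite{cm} to the compositum of all $\bZ_p$-extensions should be zero. Vanishing theorems in non-cyclotomic directions are due to Gillard and Schneps \cite{gillard, schneps} for abelian extensions of imaginary quadratic fields and to Hida \cite{hida} for Hecke characters of CM fields. He and Yan \cite{heyan} have recently treated the cyclotomic $\mu$-invariant of weight two newforms for $p=2,3$. These results rest on explicit formulas for $L$-values and so need an abelian or modular input.

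In this paper we prove vanishing theorems in which the number field is arbitrary. Let $F$ be a number field and let $\Sigma$ be a set of places of $F$ above $p$. For an algebraic extension $F'/F$ let $X_\Sigma(F')$ be the Galois group of the maximal abelian pro-$p$ extension of $F'$ which is unramified at all finite places not above $\Sigma$. We write $X=X_\emptyset$. Thus a $\bZ_p$-extension $K_\infty/K$ has $\mu=0$ if and only if $X(K_\infty)$ is finitely generated over $\bZ_p$.

\begin{theorem}
\label{theorem:main}
Let $F$ be a number field, not totally real if $p$ is odd, and assume that
\begin{equation}
\label{sigma}
\textstyle\sum_{v\in \Sigma}\, [F_v:\bQ_p] \,\le\, r_2(F).
\end{equation}
Let $K/F$ be any finite extension. Then there are infinitely many cyclic extensions $L/F$ of degree $p$ with the following property. The field $L$ has a $\bZ_p^2$-extension $L^\sharp$, containing the cyclotomic one, such that $X_\Sigma(KL_\infty)$ is finitely generated over $\bZ_p$ for all but finitely many $\bZ_p$-extensions $L_\infty/L$ inside $L^\sharp$.
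\end{theorem}

The degree of $L$ does not depend on $K$. For instance one may take $F$ imaginary quadratic, so that $[L:\bQ]=2p$. Condition \eqref{sigma} holds for $\Sigma=\emptyset$. It also holds for a $p$-adic CM type, where $X_\Sigma$ is the module in the main conjecture for the $p$-adic Hecke $L$-series of Katz \cite{katz}. For $K=F$ we obtain

\begin{coro}
\label{coro:m0}
Every number field, not totally real if $p$ is odd, has infinitely many cyclic extensions of degree $p$ for which $m_0=0$.
\end{coro}

For $p=2$ we can take $F=\bQ$, and then almost every $L$ will do.

\begin{theorem}
\label{theorem:density}
Let $K$ be any number field. For all imaginary quadratic fields $L$ outside a set of natural density zero we have
\[
\mu(KL_\infty/KL)\,=\,0
\]
for all but finitely many $\bZ_2$-extensions $L_\infty/L$.
\end{theorem}

These theorems fall short of Iwasawa's conjecture. The cyclotomic extension belongs to the family in question, but we cannot show that it is not one of the finitely many exceptions.

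The proof goes as follows. In section \ref{section:deform} we observe that certain representations induced from $L$ have a lattice on which they are congruent to the \emph{trivial} representation. A positive generic $\mu$-invariant then yields a Selmer class over $\bF(\!(T)\!)$ which deforms to first order. In section \ref{section:heights} we express the obstruction to such a deformation by height pairings, and show that well chosen ramified primes contribute poles which dominate all other terms. In section \ref{section:lifting} we construct representations with the required ramification. The theorems are deduced in section \ref{section:proofs}, the second one with the help of a sieve.

Several of the tools are borrowed. Height pairings attached to tame characters go back to Mazur and Tate \cite{mt}; for their description by Bockstein maps see \cite{nekovar}. Our use of auxiliary primes follows Kolyvagin and Taylor--Wiles, and in section \ref{section:lifting} Ramakrishna \cite{ramakrishna} and Mazur--Rubin \cite{mr}. The sieve is the one Serre \cite{serre} used for conics, applied to R{\'e}dei's factorizations of a discriminant (compare \cite{fk}).

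\medskip
\paragraph{\bf Notation}
We fix $F$, $\Sigma$ and $K$ as in Thm.\ \ref{theorem:main}. If $K'/K$ is finite then $X_\Sigma(K'L_\infty)\to X_\Sigma(KL_\infty)$ has finite cokernel. So we may and do assume that $K/F$ is Galois and $\mu_p\subseteq K$. We fix a generator of $\mu_p$ and use it to identify $\mu_p$ with $\bF_p$ over $F(\mu_p)$.

Let $S$ be a finite set of places of $F$ which contains the archimedean places, those above $p$ and those ramified in $K$, and for which the $S$-class group is trivial. We write $G_S$ for the Galois group of the maximal extension unramified outside $S$. For a place $v$ we write $G_v$ for a decomposition group and $\Fr_v$ for a Frobenius element. Cochains are continuous. Elements of $H^1(F,\bF_p)$ are called characters and are written additively.

Let $\bF\supseteq\bF_p$ be a finite splitting field for $\Gal(K/F)$ and put $E=\bF(\!(T)\!)$. Let $\ell:G_F\to\bZ_p$ be a surjection which defines the cyclotomic $\bZ_p$-extension and put $\kappa=(1+T)^\ell$. The letter $V$ denotes one of the finitely many simple $\bF[\Gal(K/F)]$-modules, and
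\[
M=V\otimes_\bF E(\kappa),\qquad E(1)=E\otimes\mu_p,\qquad M^*=\Hom_E(M,E(1)).
\]
If $\ell(g)\ne 0$ then $\kappa(g)$ is not a root of unity, so $g-1$ is invertible on $M$. Such elements $g$ exist in $G_v$ for every finite $v$.

We use Poitou--Tate duality and the Euler characteristic formulas (\cite{nsw}, Ch.\ VII and VIII). They extend to coefficients in a local field by passage to the limit. In particular, let $\cS$ be the Selmer group of a vector space $U$ for local conditions $\cL_v$, and let $\cS^*$ be the dual Selmer group. Then
\begin{equation}
\label{gw}
\dim\cS-\dim\cS^*=h^0(F,U)-h^0(F,U^*)+\sum_v\big(\dim\cL_v-h^0(F_v,U)\big).
\end{equation}

Let $\fq\nmid p$ be a prime which splits completely in $F(\mu_p)$. These are the only primes outside $p$ at which a character can ramify. After choosing a place of $\overline F$ above $\fq$ we define a linear form $e_\fq$ on $H^1(F_\fq,\bF_p)$ by
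\[
\inv_\fq(\psi\cup t)\,=\,e_\fq(\psi)\,t(\Fr_\fq)\qquad\text{for all unramified } t\in H^1(F_\fq,\mu_p).
\]
Its kernel consists of the unramified characters. We call such a prime \emph{shallow} if $\ell(\Fr_\fq)\notin p^2\bZ_p$.

\section{A deformation of the trivial representation}
\label{section:deform}

\paragraph{\bf The group $D$}
Let $A=\bZ_p[\zeta]$, where $\zeta$ is a primitive $p$-th root of unity. Put $D=A\rtimes\langle s\rangle$, where $s$ has order $p$ and acts by $\zeta$. This pro-$p$ group is generated by $s$ and $s'=(1,s)$. Its Frattini quotient is given by
\[
(\chi_D,\theta_D):D\longrightarrow\bF_p^2,\qquad (a,s^i)\mapsto \big(i,\ a \bmod (\zeta-1)\big).
\]
Let $\eta:A\to\bF_p[\![u]\!]^*$ be the character $a\mapsto(1+u)^{\Tr a}$.

\begin{lemma}
\label{lemma:lattice}
The representation $\Ind_A^D\eta$ over $\bF_p(\!(u)\!)$ contains a stable lattice $W=\bF_p[\![u]\!]^p$ on which $g\in D$ acts by
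\begin{equation}
\label{firstorder}
1+u\,\big(\chi_D(g)J+\theta_D(g)N\big)\mod u^2.
\end{equation}
Here $J,N\in\Mat_p(\bF_p)$ and $N$ is invertible. If $p=2$ there is a basis $w,w'$ of $\bF_2^2$ with $Jw=0$, $Jw'=w$, $(J+N)w=w'$ and $(J+N)w'=0$.
\end{lemma}

\begin{proof}
Identify the basis $s^i\otimes 1$ of the induced representation with the monomials $Z^i$, $0\le i<p$. Then $s$ is multiplication by $Z$ modulo $Z^p-1=(Z-1)^p$. We have $\Tr 1=p-1$ and $\Tr\zeta^i=-1$ for $0<i<p$. Hence $(1+u)s'$ is multiplication by $Z$ modulo $Z^p-(1+u)^p=(Z-1)^p-u^p$. In the basis $f_i=(Z-1)^i/u^i$ this reads
\[
s=1+uJ,\qquad (1+u)s'=1+u(J+C).
\]
Here $Jf_i=f_{i+1}$ and $Cf_i=0$ for $i<p-1$, while $Jf_{p-1}=0$ and $Cf_{p-1}=f_0$. So the $f_i$ span a stable lattice $W$, and $D$ acts trivially on $W/u$. The coefficient of $u$ is then a homomorphism on $D$, which gives \eqref{firstorder} with $N=C-1$. This matrix is invertible as $C^2=0$. For $p=2$ take $w=f_1$ and $w'=f_0+f_1$.
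\end{proof}

\begin{definition}
A pair $(\chi,\theta)$ of linearly independent characters is called liftable if it is of the form $(\chi_D,\theta_D)\circ\varphi$ for a continuous homomorphism $\varphi:G_F\to D$.
\end{definition}

Let $(\chi,\theta)$ be liftable. Then $\varphi$ is surjective. Let $L/F$ be the extension of degree $p$ defined by $\chi$, so that $\varphi(G_L)=A$. The nonzero homomorphisms $\ell$ and $\Tr\circ\varphi$ from $G_L$ to $\bZ_p$ are linearly independent, because the first is fixed by $\Gal(L/F)$ and the conjugates of the second add up to zero. So they define a $\bZ_p^2$-extension $L^\sharp/L$. We regard $W$ as a $G_F$-module and $\eta$ as a character of $G_L$. Let $S'$ be the union of $S$ with the set of primes ramified in $L$. Then $\varphi$ factors through $G_{S'}$.

\medskip
\paragraph{\bf First order cocycles}
Put $\Gamma=\Gal(KL^\sharp/KL)\cong\bZ_p^2$. The $\bZ_p[\![\Gamma]\!]$-module $X_\Sigma(KL^\sharp)$ is finitely generated \cite{greenberg}.

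\begin{prop}
\label{prop:cocycle}
Assume that $L\not\subseteq K$ and that $X_\Sigma(KL^\sharp)/p$ is not a torsion $\bF_p[\![\Gamma]\!]$-module. Then for some $V$ there is a cocycle $x:G_{S'}\to M\otimes_{\bF_p}W/u^2$ such that

\noindent (i) $x$ is a coboundary on $G_v$ for every finite $v\notin\Sigma$;

\noindent (ii) $x \bmod u$ is not a coboundary.
\end{prop}

\begin{proof}
Let $B=\bF[\![T,u]\!]$ and let $\cQ$ be its field of fractions. The character $\kappa\eta$ embeds $\bF_p[\![\Gamma]\!]$ into $B$. The group $\Gamma$ is central in $\cG=\Gal(KL^\sharp/L)$, with quotient $\Gal(K/F)$. So the twist of $X_\Sigma(KL^\sharp)\otimes_{\bZ_p[\![\Gamma]\!]}\cQ$ by $(\kappa\eta)^{-1}$ is a nonzero representation of $\Gal(K/F)$. Passing to a simple quotient and clearing denominators we get a nonzero $\cG$-homomorphism
\[
f:X_\Sigma(KL^\sharp)\longrightarrow V\otimes_\bF B(\kappa\eta).
\]
We view $f$ as a homomorphism on $\cN=\ker(G_L\to\cG)$.

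Choose $\gamma\in G_{KL}$ with $\ell(\gamma)\ne0$ and put $x'(g)=f(\gamma g\gamma^{-1}g^{-1})$ for $g\in G_L$. This is a cocycle, unramified outside $S'$. Its restriction to $\cN$ is $(\kappa\eta(\gamma)-1)f$, so its class is not $B$-torsion.

Let $w$ be a finite place of $L$ not above $\Sigma$ and choose $\gamma_w\in G_w\cap G_{KL}$ with $\ell(\gamma_w)\ne0$. The commutator of $\gamma_w$ with any $g\in G_w$ lies in $\cN$ and in the inertia group. Hence $x'(\gamma_wg)=x'(g\gamma_w)$, that is
\[
(\kappa\eta(\gamma_w)-1)\,x'(g)=(g-1)\,x'(\gamma_w).
\]
Thus the class of $x'$ is torsion at $w$.

Let $\bV=V\otimes_\bF B(\kappa)\otimes_{\bF_p[\![u]\!]}W$. By Shapiro's lemma and Lemma \ref{lemma:lattice} we obtain a cocycle $x:G_{S'}\to\bV$ whose class is not torsion, but is torsion at every finite $v\notin\Sigma$. Let $\bV_{(u)}$ be the localization at the prime $(u)$. If $\ell(g)\ne0$ then $g-1$ is invertible on $\bV_{(u)}$, since it is so on $\bV_{(u)}/u=M^p$. Fix such an element $g_0$.

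We subtract a coboundary so that $x(g_0)=0$ and clear denominators. Then we divide by a power of $u$ so that $x\not\equiv0 \bmod u$. A coboundary with values in $M^p$ which vanishes at $g_0$ is zero, so (ii) holds. For finite $v\notin\Sigma$ we have $x|_{G_v}=dc$ with $c\in\bV\otimes_B\cQ$. Evaluating at some $g\in G_v$ with $\ell(g)\neq 0$ shows that $c\in\bV_{(u)}$. Since $\bV_{(u)}/u^2=M\otimes W/u^2$, the reduction of $x$ modulo $u^2$ has the required properties.
\end{proof}

\section{Height pairings and their poles}
\label{section:heights}

\paragraph{\bf Definition of the pairing}
Fix $V$ and put
\begin{align*}
\cS&=\{x\in H^1(G_S,M)\mid x_v=0 \text{ for all finite } v\in S-\Sigma\},\\
\cS^*&=\{y\in H^1(G_S,M^*)\mid y_v=0 \text{ for } v\in\Sigma \text{ and for } v|\infty\}.
\end{align*}
The groups $H^0(F_v,M)$ and $H^2(F_v,M)$ vanish for finite $v$. In \eqref{gw} a place $v\in\Sigma$ therefore contributes $[F_v:\bQ_p]\dim V$, and the other finite places contribute $0$. A complex place contributes $-\dim V$ and a real place contributes $h^1-h^0\le0$. So \eqref{sigma} implies
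\[
m:=\dim_E\cS\,\le\,\dim_E\cS^*.
\]
We fix cocycles $x_1,\dots,x_m$ representing a basis of $\cS$ and cocycles $y_1,\dots,y_m$ representing linearly independent classes in $\cS^*$.

Let $Y_i=E(1)\oplus M$ be the extension of $M$ by $E(1)$ with action
\[
g(a,c)=\big(ga+\langle y_i(g),gc\rangle,\ gc\big).
\]
For $v\in\Sigma$ and for $v|\infty$ we fix a $G_v$-equivariant section $s_{i,v}:M\to Y_i$. The obstruction to lifting $x_j$ to $Y_i$ lies in $H^2(G_S,\mu_p)\otimes E$ and is trivial at every $v\in S$. It vanishes because the $S$-class group is trivial. We fix a cocycle $\tilde x_{ij}=(z_{ij},x_j):G_S\to Y_i$.

For each place $v$ we define a cocycle $t_{ij,v}:G_v\to E(1)$. If $v\in\Sigma$ or $v|\infty$ we put $t_{ij,v}=\tilde x_{ij}-s_{i,v}x_j$. Otherwise $x_j|_{G_v}=dc_{j,v}$ for a unique $c_{j,v}\in M$, and we put $t_{ij,v}=\tilde x_{ij}-d(0,c_{j,v})$. It is unramified if $v\notin S$. For a character $\psi$ we define
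\[
R(\psi)=R_V(\psi)=\Big(\sum_v\inv_v(\psi\cup t_{ij,v})\Big)_{i,j}\ \in\ \Mat_m(E).
\]
The sum is finite and $R$ is additive in $\psi$. None of our choices depends on $\psi$. If $m=0$ the empty matrix counts as invertible.

\begin{prop}
\label{prop:criterion}
Let $(\chi,\theta)$ be liftable with $L\not\subseteq K$. Assume that
\begin{equation}
\label{matrix}
R_V(\chi)\otimes J+R_V(\theta)\otimes N
\end{equation}
is invertible for every $V$. Then $X_\Sigma(KL_\infty)$ is finitely generated over $\bZ_p$ for all but finitely many $\bZ_p$-extensions $L_\infty/L$ inside $L^\sharp$.
\end{prop}

\begin{proof}
We first show that there is no cocycle $x$ as in Prop.\ \ref{prop:cocycle}. By (i) the reduction $x\bmod u$ factors through $G_S$ and its components lie in $\cS$. After subtracting a coboundary we have $x\equiv\sum_jx_j\otimes w_j \bmod u$ with $w_j\in E^p$. By (ii) the $w_j$ are not all zero.

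Fix $i$. Choose a cochain $\tilde x:G_{S'}\to Y_i\otimes W/u^2$ which lifts $x$ and reduces to $\sum_j\tilde x_{ij}\otimes w_j$ modulo $u$. Then $d\tilde x=u\omega$, where $\omega$ is a $2$-cocycle with values in $E(1)^p$.

On $G_v$ the cocycle $x$ has a lift which is again a cocycle. It is $s_{i,v}x$ if $v\in\Sigma$ or $v|\infty$. At the other places it is $d(0,c)$, where $x|_{G_v}=dc$. The difference between $\tilde x$ and this lift is a cochain $t=t'+ut''$ with values in $E(1)\otimes W/u^2$. By the uniqueness of the $c_{j,v}$ we have $t'=\sum_jt_{ij,v}\otimes w_j$. From $dt=u\omega$ and \eqref{firstorder} we get
\[
\omega|_{G_v}=dt''+(\chi J+\theta N)\cup t'.
\]
The local invariants of $\omega$ add up to zero. Hence
\[
\sum_j\big(R(\chi)_{ij}J+R(\theta)_{ij}N\big)w_j=0
\]
for all $i$, contrary to the assumption.

By Prop.\ \ref{prop:cocycle} the module $X_\Sigma(KL^\sharp)/p$ is therefore killed by some $f\ne0$ in $\bF_p[\![\Gamma]\!]$. Given $L_\infty$, let $\gamma$ be a generator of the direct summand $\Gal(KL^\sharp/KL_\infty)$ of $\Gamma$. Different $L_\infty$ give different prime ideals $(\gamma-1)$ of height one, and only finitely many of these contain $f$. For all other $L_\infty$ the group $X_\Sigma(KL^\sharp)/(p,\gamma-1)$ is finite. It maps to $X_\Sigma(KL_\infty)/p$ with cokernel of order at most $p$. So $X_\Sigma(KL_\infty)/p$ is finite.
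\end{proof}

\paragraph{\bf Local terms}
By the definition of $e_\fq$ we have
\begin{equation}
\label{decomp}
R(\psi)=R_S(\psi)+\sum_{\fq\notin S}e_\fq(\psi)\,r_\fq .
\end{equation}
Here $R_S(\psi)$ is the contribution of $S$, which takes only finitely many values. With $g=\Fr_\fq$, the matrix $r_\fq$ has the entries
\begin{equation}
\label{local}
t_{ij,\fq}(g)=z_{ij}(g)-\big\langle y_i(g),\,g(g-1)^{-1}x_j(g)\big\rangle .
\end{equation}
Let $H=G_K\cap\ker\ell$. For $g\in G_K$ put $b(g)=b_V(g)=(\langle y_i(g),x_j(g)\rangle)_{i,j}$.

\begin{lemma}
\label{lemma:poles}
(a) The matrices $r_\fq$ for shallow $\fq\notin S$ form a bounded set.

\noindent (b) Let $\sigma\in H$ and $\nu\ge1$. For every sufficiently large $n$ there is a set of primes $\fq$ of positive density, split completely in $K$, such that for a suitable place above $\fq$ and for all $V$
\[
T^{p^n}r_\fq\,\equiv\,-b(\sigma)\mod T^\nu .
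\]
\end{lemma}

\begin{proof}
(a) The right hand side of \eqref{local} is continuous on the compact set of all $g$ with $\ell(g)\notin p^2\bZ_p$.

(b) Let $g=\Fr_\fq$ lie in $G_K$ and satisfy $\ell(g)\equiv p^n \bmod p^{n+1}$. Then $g$ acts on $M$ by the scalar $\kappa(g)\equiv1+T^{p^n} \bmod T^{2p^n}$. Since $z_{ij}$ and $b$ are bounded, \eqref{local} gives $T^{p^n}r_\fq=-b(g)+O(T^{p^n})$.

Choose $\gamma\in G_K$ with $\ell(\gamma)=p^{n_0}$. On $G_K$ the cocycles $x_j$ and $y_i$ factor through a pro-$p$ group. Hence $b(\sigma\gamma^{p^{n-n_0}})\to b(\sigma)$ as $n\to\infty$. It remains to apply Chebotarev's theorem to a small neighborhood of $\sigma\gamma^{p^{n-n_0}}$.
\end{proof}

Let $\cB\subseteq\prod_V\Mat_{m}(E)$ be the additive group generated by the $b(\sigma)$, $\sigma\in H$. Fix $\gamma\in G_K$ with $\alpha=\kappa(\gamma)\ne1$.

\begin{lemma}
\label{lemma:span}
$\cB$ is a module over the infinite ring $\bF_p[\alpha+\alpha^{-1}]$, and its projection to each factor spans $\Mat_m(E)$ over $E$. Moreover there are $\sigma_1,\dots,\sigma_k\in H$ such that $\sum_ib_V(\sigma_i)$ is invertible for every $V$.
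\end{lemma}

\begin{proof}
The restrictions of $x_j$ and $y_i$ to $H$ are $G_F$-equivariant homomorphisms. Put $b(\sigma,\tau)=(\langle y_i(\sigma),x_j(\tau)\rangle)_{i,j}$. Expanding $b(\sigma\gamma^n\tau\gamma^{-n})$ we find
\[
\alpha^n\,b(\sigma,\tau)+\alpha^{-n}\,b(\tau,\sigma)\ \in\ \cB\qquad(\sigma,\tau\in H,\ n\in\bZ).
\]
Taking $\sigma=\tau$ and $n=1$ gives the module structure. Taking $n=0,1$ and using $\alpha\ne\alpha^{-1}$ shows that the span $E\cB$ contains every $b(\sigma,\tau)$.

The vectors $(x_j(\tau))_j$, $\tau\in H$, span a $G_F$-stable subspace of $M^m$. Suppose that it is proper. As $M$ is absolutely simple, some nontrivial linear combination of the $x_j$ then vanishes on $H$. This is impossible: the central element $\gamma$ of $G_F/H$ acts by $\alpha\ne1$, so $H^1(G_F/H,M)=0$. In the same way the vectors $(y_i(\sigma))_i$ span $(M^*)^m$. Hence the $b_V(\sigma,\tau)$ span $\Mat_m(E)$.

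It follows that the product of the determinants of all components is a nonzero polynomial on $E\cB$. Being a module over an infinite subring of $E$, the group $\cB$ is Zariski dense in $E\cB$. Finally, every element of $\cB$ is a sum of elements $b(\sigma)$ since $p\cB=0$.
\end{proof}

\section{Construction of liftable pairs}
\label{section:lifting}

\paragraph{\bf A dimension count}
Put $r=r_2(F)$ if $p$ is odd and $r=r_1(F)+r_2(F)$ if $p=2$. By assumption $r\ge1$. Put $\delta=1$ if $\mu_p\subseteq F$ and $\delta=0$ otherwise. For $v|p$ let $\cF_v$ be the image of $H^1(F_v,\bZ_p)$ in $H^1(F_v,\bF_p)$. It has dimension $[F_v:\bQ_p]+1$, and $\dim\cF_v^\perp\le1$.

\begin{lemma}
\label{lemma:lift}
Let $\chi\ne0$ be a character, ramified at all real places if $p=2$. The characters $\theta$ for which $(\chi,\theta)$ comes from a homomorphism $G_F\to D$ form a vector space of dimension at least $r+1$. Each of them satisfies

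\noindent (i) $\theta$ is unramified at every $v\nmid p$ at which $\chi$ is unramified;

\noindent (ii) $\theta_v\in\bF_p\chi_v$ at every $v\nmid p$ at which $\chi$ is ramified;

\noindent (iii) $\theta_v\in\cF_v$ at every $v|p$ with $\chi_v=0$.
\end{lemma}

\begin{proof}
Let $G_F$ act on $A$ through $\zeta^\chi$. The homomorphisms in question are the maps $(f,s^\chi)$ with $f$ a cocycle, and $\theta=f \bmod (\zeta-1)$. On the kernel of $\chi$ the map $f$ is a homomorphism to $\bZ_p^{p-1}$, so it is unramified outside $p$. This proves (i) and identifies our space with $H^1(G_{S'},A)/(\zeta-1)$.

The $A$-module $H^1(G_{S'},A)$ has rank at least $r$ by the Euler characteristic formula. Its $(\zeta-1)$-torsion is $H^0(G_{S'},\bF_p)\ne0$. This gives the dimension.

For a finite place as in (ii) we have $H^1(F_v,A[1/p])=0$. So $H^1(F_v,A)$ is generated by the cocycle $(\zeta^\chi-1)/(\zeta-1)$, whose reduction is $\chi_v$. At a real place (ii) is no condition. Finally (iii) holds because $G_v$ acts trivially on $A$.
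\end{proof}

Suppose in addition that $\chi_v=0$ for all $v|p$. We denote by $\Theta(\chi)$ the Selmer group defined by (i)--(iii), and by $\Theta^*(\chi)\subseteq H^1(F,\mu_p)$ its dual. By \eqref{gw} we have
\begin{equation}
\label{theta}
\dim\Theta(\chi)=\dim\Theta^*(\chi)+r+1-\delta.
\end{equation}
If $\dim\Theta(\chi)\le r+1$, then Lemma \ref{lemma:lift} shows that $(\chi,\theta)$ is liftable for every $\theta\in\Theta(\chi)-\bF_p\chi$.

\medskip
\paragraph{\bf Auxiliary primes}
We need two standard facts about a finite set $S_1\supseteq S$.

\noindent (P1) Let $\psi_v\in H^1(F_v,\bF_p)$ be given for $v\in S_1$, and let $\fq_1,\dots,\fq_k\notin S_1$ be primes split in $F(\mu_p)$. Suppose that
\[
\sum_{v\in S_1}\inv_v(\psi_v\cup y)+\sum_iy(\Fr_{\fq_i})=0\qquad\text{for all } y\in H^1(G_{S_1},\mu_p).
\]
Then there is a character $\psi$ with the given components at $S_1$, with $e_{\fq_i}(\psi)=1$ for all $i$, and unramified elsewhere. This is Poitou--Tate duality.

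\noindent (P2) Every linear form on $H^1(G_{S_1},\mu_p)$ is evaluation at $\Fr_\fq$ for infinitely many shallow primes $\fq$. If $\delta=0$ one can at the same time prescribe a linear form on $H^1(G_{S_1},\bF_p)$.

Indeed, both groups embed into $\Hom(G_{F(\mu_p)},\bF_p)$, and for $\delta=0$ they lie in different eigenspaces of $\Gal(F(\mu_p)/F)$. So the forms are given by some $\sigma\in G_{F(\mu_p)}$. If $\ell(\sigma)\in p^2\bZ_p$ we replace $\sigma$ by $\sigma g^p$, where $g\in G_{F(\mu_p)}$ and $\ell(g)=1$. Then we apply Chebotarev's theorem.

In particular, any local components at $S_1$ are realized by a character which is ramified outside $S_1$ at exactly one prime, and this prime can be taken shallow.

\begin{prop}
\label{prop:pairs}
Let $Q_0,Q_1$ be disjoint nonempty finite sets of primes outside $S$ which split in $F(\mu_p)$. There is a liftable pair $(\chi,\theta)$ with
\[
\big(e_\fq(\chi),e_\fq(\theta)\big)=\begin{cases}(-1,0)&\text{if }\fq\in Q_0,\\ (1,1)&\text{if }\fq\in Q_1,\end{cases}
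\]
such that all other primes outside $S$ at which $\chi$ or $\theta$ ramifies are shallow.
\end{prop}

\begin{proof}
We first construct a pair which satisfies the local conditions. Fix $v_0|p$ and $\beta\in\cF_{v_0}$. If $\delta=1$ we require $\beta\notin\cF_{v_0}^\perp$. Put $S_1=S\cup Q_0\cup Q_1$.

Choose a character $\chi_0$ which equals $-\beta$ at $v_0$, has $e_\fq=-1$ on $Q_0$, is nontrivial at the real places if $p=2$, and is trivial at the other places of $S_1$. We take it ramified outside $S_1$ at a single shallow prime $\fa_0$. Next choose $\theta$ which equals $\beta$ at $v_0$, has $e_\fq=1$ on $Q_1$, and is trivial at the other places of $S_1\cup\{\fa_0\}$. We take it ramified at a single further shallow prime $\fa_1$.

We may assume that $\chi_0$ is trivial at $\fa_1$. For $\delta=0$ this can be arranged by (P2). For $\delta=1$ it follows from the reciprocity law for $\theta\cup\chi_0$, because $\beta\cup\beta=0$. (If $p=2$ then $\beta\cup\beta$ is the obstruction to lifting $\beta$ to $\bZ/4\bZ$.) Now $\chi'=\chi_0+\theta$ is trivial at all $v|p$ and $\theta\in\Theta(\chi')$. If $\delta=1$ then $\theta\notin\Theta^*(\chi')$, by the choice of $\beta$.

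We now shrink the Selmer group without losing $\theta$. Put $S_2=S_1\cup\{\fa_0,\fa_1\}$ and $h=\dim\Theta^*(\chi')$. By \eqref{theta} the quotient $\Theta(\chi')/\bF_p\theta$ has dimension $h+r-\delta\ge h+1-\delta$. We claim that there are shallow primes $\fb_0,\dots,\fb_h\notin S_2$ whose Frobenius elements $g_0,\dots,g_h$ satisfy
\begin{itemize}
\item[(a)] $\sum_iy(g_i)=0$ for all $y\in H^1(G_{S_2},\mu_p)$;
\item[(b)] $g_1,\dots,g_h$ give a basis of the linear forms on $\Theta^*(\chi')$;
\item[(c)] $\theta(g_i)=0$ for all $i$, and the $g_i$ span a space of linear forms on $\Theta(\chi')$ of dimension $h+1-\delta$.
\end{itemize}
For $\delta=0$ this is immediate from (P2). For $\delta=1$ the space $\Theta^*(\chi')$ injects into $H^1(G_{S_2},\bF_p)/\bF_p\theta$, and $\Theta(\chi')/\bF_p\theta$ is a subspace of dimension at least $h$. So there is a linear map from $H^1(G_{S_2},\bF_p)/\bF_p\theta$ to $\bF_p^h$ which is bijective on the first subspace and surjective on the second. We realize its coordinates by $g_1,\dots,g_h$ and minus their sum by $g_0$.

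By (a) and (P1) there is a character $\psi$ which is trivial at $S_2$, has $e_{\fb_i}(\psi)=1$ for all $i$, and is unramified elsewhere. Put $\chi=\chi'+\psi$. Then $\theta\in\Theta(\chi)$ by (c).

Let $\theta'\in\Theta(\chi)$. The reciprocity law gives $\sum_ie_{\fb_i}(\theta')y(g_i)=0$ for all $y\in\Theta^*(\chi')$. By (a) and (b) the $e_{\fb_i}(\theta')$ therefore have a common value $c$. By condition (ii) the character $\theta'-c\chi$ is trivial at every $\fb_i$. So it lies in $\Theta(\chi')$ and vanishes at all $g_i$. By (c) and \eqref{theta} we obtain
\[
\dim\Theta(\chi)\le1+\dim\Theta(\chi')-(h+1-\delta)=r+1.
\]
The values of $e_\fq$ on $Q_0$ and $Q_1$ show that $\chi$ and $\theta$ are independent. Hence the pair is liftable.
\end{proof}

\section{Proof of the main results}
\label{section:proofs}

\paragraph{\bf Proof of Theorem \ref{theorem:main}}
Choose $\sigma_1,\dots,\sigma_k$ as in Lemma \ref{lemma:span}, with $k\ge1$, and put $b_V=\sum_ib_V(\sigma_i)$. Choose $\nu$ so large that for each $V$ every matrix congruent to $-b_V\otimes N$ modulo $T^\nu$ is invertible.

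Let $n$ be large. For each $i$ choose two primes as in Lemma \ref{lemma:poles} (b) for $\sigma_i$, all $2k$ of them distinct. Put one into $Q_0$ and the other into $Q_1$, and let $(\chi,\theta)$ be given by Prop.\ \ref{prop:pairs}.

In \eqref{decomp} the total contribution of $S$ and of the shallow primes is bounded independently of $n$. This follows from Lemma \ref{lemma:poles} (a) and the ultrametric inequality, however many shallow primes there are. So for large $n$ we have
\[
T^{p^n}R_V(\chi)\equiv0,\qquad T^{p^n}R_V(\theta)\equiv-b_V\mod T^\nu .
\]
Hence \eqref{matrix} is invertible. As $L/F$ is ramified outside $S$ we have $L\not\subseteq K$, and Prop.\ \ref{prop:criterion} applies. The primes in $Q_0$ can be taken arbitrarily large, so we get infinitely many $L$. \qed

\medskip
\paragraph{\bf Proof of Corollary \ref{coro:m0}}
Apply the theorem with $K=F$ and $\Sigma=\emptyset$. No finite prime splits completely in $L^\sharp$. So we can choose $L_\infty$ such that $X(L_\infty)$ is finitely generated over $\bZ_p$ and $L_\infty$ has only finitely many primes above $p$.

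Let $\tilde L$ be the compositum of all $\bZ_p$-extensions of $L$ and put $\Delta=\Gal(\tilde L/L_\infty)$. Let $\cG$ be the Galois group over $L_\infty$ of the maximal unramified abelian pro-$p$ extension of $\tilde L$. Then $X(L_\infty)$ is the quotient of $\cG^{\rm ab}$ by finitely many inertia groups, and the inertia groups in $\cG$ embed into $\Delta$. Hence $\cG$ is finitely generated. As $\Delta$ is finitely presented, $X(\tilde L)=\ker(\cG\to\Delta)$ is finitely generated over $\bZ_p[\![\Delta]\!]$. Therefore $X(\tilde L)/p$ is torsion over $\bF_p[\![\Gal(\tilde L/L)]\!]$, which means that $m_0=0$. \qed

\medskip
\paragraph{\bf Heights of random quadratic characters}
From now on $p=2$, $F=\bQ$ and $\Sigma=\emptyset$. The letters $a,b$ denote odd squarefree positive integers, $q$ denotes an odd prime, and $\epsilon,\epsilon'\in\{\pm1,\pm2\}$. We write $\chi_c$ for the character of $\bQ(\sqrt c)$ and $\omega(a)$ for the number of prime factors of $a$.

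Let $\cE$ be the set of all $a$ such that $R_V(\chi_{\epsilon a})$ is singular for some $V$ and some $\epsilon$. For real $x$ let $\bfP_x$ be the law of the random integer $a$ which is obtained by including each $q\le x$ independently with probability $1/(2q+1)$. Thus
\begin{equation}
\label{mass}
\bfP_x(\{a\})\asymp\frac{2^{-\omega(a)}}{a\sqrt{\log x}}\qquad(a\le x).
\end{equation}

\begin{lemma}
\label{lemma:random}
$\bfP_x(\cE)\to0$ as $x\to\infty$.
\end{lemma}

\begin{proof}
We treat each $V$ and $\epsilon$ separately. Let $\Lambda$ be a finite subgroup of $\bF_2[\alpha+\alpha^{-1}]$. By Lemma \ref{lemma:span} the $V$-component of $\cB$ contains an $E$-basis $(C_i)$ of $\Mat_m(E)$, and hence the finite group $\cB_0=\bigoplus_i\Lambda C_i$.

We claim that there is a $\nu$ with the following property. For every $Z\in\Mat_m(E)$, the proportion of $C\in\cB_0$ for which $Z+C$ is congruent modulo $T^\nu$ to a singular matrix is at most $m/\#\Lambda$. If not, there is a counterexample $Z_\nu$ for every $\nu$. Scale the polynomials $C\mapsto\det(Z_\nu+C)$ so that their largest coefficient has absolute value $1$. Since $E$ is locally compact, a subsequence converges to a nonzero polynomial of degree at most $m$ which vanishes on a proportion greater than $m/\#\Lambda$ of the grid $\cB_0$. This contradicts the Schwartz--Zippel lemma.

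The group $\cB_0$ lies in the group $\cB_1$ generated by finitely many matrices $b(\sigma_1),\dots,b(\sigma_k)$. By \eqref{decomp} and Lemma \ref{lemma:poles} (b) there are an $n$ and sets of primes $P_1,\dots,P_k$ with $\sum_{q\in P_i}1/q=\infty$ such that $T^{2^n}R(\chi_q)\equiv b(\sigma_i) \bmod T^\nu$ for $q\in P_i$. After shrinking them we may assume that the $P_i$ are disjoint. Let $n_i$ be the number of prime factors of $a$ in $P_i$. Then
\[
T^{2^n}R(\chi_{\epsilon a})\equiv Z+\sum_in_i\,b(\sigma_i)\mod T^\nu,
\]
where $Z$ depends only on the other prime factors of $a$. The parities of the $n_i$ are independent of each other and of $Z$, and they become uniformly distributed as $x\to\infty$. So the sum becomes uniformly distributed in $\cB_1$. We apply the claim to each coset of $\cB_0$ and find that $R(\chi_{\epsilon a})$ is singular with probability at most $m/\#\Lambda+o(1)$. Since $\Lambda$ is arbitrary, the lemma follows.
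\end{proof}

\paragraph{\bf Sieve estimates}
Fix $\epsilon$. In what follows we always assume $\epsilon a\ne1$. For $y\ge3$ put
\[
G_y(a)=\exp\Big(\sum_{q\le y}\frac{\left(\frac{\epsilon a}{q}\right)+1_{q|a}}{q}\Big),\qquad w_y(a)=\frac{2^{\omega(a)}}{\#\{n\le y:\ n|a\}}.
\]

\begin{lemma}
\label{lemma:moments}
(a) $\sum_{a\le x}2^{-\omega(a)}G_y(a)/a\ll\sqrt{\log x}$, uniformly for $x\ge2$ and $y\ge 3$.

\noindent (b) Let $0<\rho<1$ and $y=x^{\rho/4}$. The $\bfP_x$-expectation of $w_y(a)^4\,1_{a\le x}$ is $O_\rho(1)$.
\end{lemma}

\begin{proof}
(a) For fixed $a$ the quantity $G_y(a)$ is bounded in $y$. So it suffices to prove
\[
\sum_{x<a\le2x}2^{-\omega(a)}G_y(a)\ll x/\sqrt{\log x}
\]
for large $x$. We split the sum over $q$ at $y_0=\frac1{10}\log x$, $y_1=(\log x)^{10}$ and $y_2=x^{1/10}$. The primes $y_0<q\le y_1$, and the terms $1_{q|a}/q$ with $q>y_0$, contribute $O(1)$ to the exponent.

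Let $L_z(s,\psi)$ be the $L$-series of a nonprincipal Dirichlet character $\psi$ modulo $f$ without the Euler factors at the primes $\le z$. Then $L_z(s,\psi)\ll\log(fz)/\log z$ for real $s>1$ (\cite{kou}, \S4). Taking $z=y_2$ and $s=1+1/\log y$, we see that the contribution of the primes $q>y_2$ is bounded from above. In particular $G_y(a)\ll\log x$ for all $a$ in our range.

Let $\xi(a)$ be the sum of $\left(\frac{\epsilon a}{q}\right)/q$ over $y_1<q\le\min(y,y_2)$. Expanding the square and summing over all integers up to $2x$ gives $\sum_a\xi(a)^2\ll x/y_1+y_2^2$. So the $a$ with $|\xi(a)|>1$ are negligible.

It remains to deal with the primes $q\le y_0$. Their product $P$ is at most $x^{1/5}$. Write $a=da'$ with $d=(a,P)$. Shiu's theorem \cite{shiu} states that for a multiplicative function $0\le g\le1$, a reduced class $c$ modulo $P$ and $P\le z^{1/2}$
\[
\sum_{n\le z,\ n\equiv c\ (P)}g(n)\ll\frac{z}{\varphi(P)\log z}\exp\Big(\sum_{q\le z,\ q\nmid P}\frac{g(q)}q\Big).
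\]
So the sum of $2^{-\omega(a')}$ over $a'\le2x/d$ in a reduced class is
\[
\ll\frac{x}{d\,\varphi(P)\sqrt{\log x\,\log y_0}}.
\]
The remaining factor of $G_y(da')$ depends only on the class of $a'$. Its mean over the reduced classes is $\ll\prod_{q|d}e^{1/q}$. Finally $\sum_{d|P}\prod_{q|d}e^{1/q}/(2q)\ll\sqrt{\log y_0}$, which proves (a).

(b) Let $a_j$ be the product of the prime factors of $a$ which are at most $x^{1/j}$. If $a\le x$ and $j\ge1$ is minimal with $a_j\le y$, then $w_y(a)\le2^j$. Put $t=16j/(\rho\log x)$. Then
\[
\bfP_x(a_j>y)\le y^{-t}\prod_{q\le x^{1/j}}\Big(1+\frac{q^t-1}{2q+1}\Big)\ll_\rho e^{-4j}.
\]
The assertion follows since $\sum_j16^je^{-4j}$ converges.
\end{proof}

\paragraph{\bf Proof of Theorem \ref{theorem:density}}
Let $L=\bQ(\sqrt{-d})$ with $d\le x$ squarefree and $L\not\subseteq K$, and put $\chi=\chi_{-d}$. By Lemma \ref{lemma:lift} there is a liftable pair $(\chi,\theta)$. The field $L^\sharp$ is then the compositum of all $\bZ_2$-extensions of $L$.

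Write $\theta=\chi_{\epsilon a}$ and $\chi+\theta=\chi_{\epsilon'b}$. Both characters are nontrivial. Conditions (i) and (ii) of Lemma \ref{lemma:lift} say that $ab$ is the odd part of $d$ and that
\begin{equation}
\label{redei}
\Big(\frac{\epsilon a}{q}\Big)=1\ \text{ for } q|b,\qquad\Big(\frac{\epsilon'b}{q}\Big)=1\ \text{ for } q|a.
\end{equation}
The matrix \eqref{matrix} is equal to $R(\chi_{\epsilon'b})\otimes J+R(\chi_{\epsilon a})\otimes(J+N)$. By the last assertion of Lemma \ref{lemma:lattice} it is invertible unless $a$ or $b$ lies in $\cE$. So by Prop.\ \ref{prop:criterion} and by symmetry it suffices to show, for fixed $\epsilon$ and $\epsilon'$, that only $o(x)$ pairs $(a,b)$ satisfy $ab\le x$, \eqref{redei} and $a\in\cE$.

Fix $a$ and let $3\le y\le(x/a)^{1/4}$. The large sieve \cite{montgomery} states that a set of positive integers $\le z$ which avoids $k_q$ classes modulo each $q$ has at most
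\[
2z\,\Big/\sum_{n\le\sqrt z}\ \prod_{q|n}\frac{k_q}{q-k_q}
\]
elements, where $n$ runs over odd squarefree numbers. By \eqref{redei} the integer $b$ avoids $(q+1)/2$ classes if $q|a$, and one class if $\left(\frac{\epsilon a}{q}\right)=-1$. We keep only the $n=n_1n_2$ with $n_1,n_2\le y$, where $n_1|a$ and $n_2$ is composed of primes of the second kind. We have
\[
\sum_{n_2}\frac1{n_2}\ \gg\ \log y\prod_{q\le y,\ (\epsilon a/q)\ne-1}\Big(1+\frac1q\Big)^{-1}\ \gg\ \Big(\frac{\log y}{G_y(a)}\Big)^{1/2}.
\]
Hence the number of $b\le x/a$ satisfying \eqref{redei} is
\begin{equation}
\label{sieve}
\ll\ \frac{x}{\sqrt{\log y}}\cdot\frac{2^{-\omega(a)}}{a}\,w_y(a)\,G_y(a)^{1/2}.
\end{equation}

Let $0<\rho<1/8$ and let $x$ be large. For $a\le x^\rho$ we take $y=x^{1/8}$, so that $w_y(a)=1$. By \eqref{sieve}, Lemma \ref{lemma:moments} (a) and the inequality $G^{1/2}\le1+G$, there are $O(\sqrt\rho\,x)$ pairs with $a\le x^\rho$. By symmetry the same bound holds for the pairs with $b\le x^\rho$.

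For the other pairs we have $a\le x^{1-\rho}$, and we take $y=x^{\rho/4}$. We sum \eqref{sieve} over $a\in\cE$ and apply H{\"o}lder's inequality with exponents $4,4,2$. By \eqref{mass} and Lemma \ref{lemma:moments} the result is $O_\rho(x\,\bfP_x(\cE)^{1/4})$. This is $o(x)$ by Lemma \ref{lemma:random}. Letting $\rho\to0$ completes the proof. \qed

\end{document}
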